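\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=20truemm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem*{rmk}{Remark}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newcommand{\HHH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\FFF}{\mathbf F}
\newcommand{\MM}{\mathcal M}
\newcommand{\NNN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\frakA}{\mathfrak A}
\newcommand{\frakL}{\mathfrak L}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{{\boldsymbol\varepsilon}}
\newcommand{\be}{\mathbf e}
\newcommand{\cl}{\mathrm{cl}}

\begin{document}
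\title{On continuous free products and free black noises}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A free noise is a stationary decomposition of a $W^*$-probability space as a free product over the intervals of the real line. Yang's free Poisson functor produces a free noise from every pseudo left Hilbert algebra. We determine how far these examples go. Without assuming a trace, we show that the free L\'evy processes in any free noise form a pseudo left Hilbert algebra and generate its free Poisson noise. They generate the whole noise exactly when it extends countably additively to measurable sets. Our main result is that there exist free black noises: nontrivial free noises that contain no free L\'evy process. This is the free analogue of a theorem of Tsirelson and Vershik. We construct continuum many non-isomorphic black noises on the free group factor $L(\FFF_\infty)$, all with the shift and the filtration of a single free Brownian motion, as well as examples of type III. As an application, the filtration of a free L\'evy process is the filtration of a black noise if and only if the process has a semicircular part or an infinite L\'evy measure.
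\end{abstract}

\tableofcontents

\section{Introduction}

Since Voiculescu's free Gaussian functor \cite{VDN92}, processes with free increments have been built on the full Fock space. Glockner, Sch\"urmann and Speicher \cite{GSS92} realized free white noises by creation, annihilation and preservation operators, and Shlyakhtenko \cite{Shl97} extended the Gaussian functor to nontracial states. Yang \cite{Yan25} recently gave a single functor $\frakA\mapsto\Gamma(\frakA)$, defined on pseudo left Hilbert algebras, which covers free Araki-Woods algebras and the algebras of free Poisson random weights. He used it to prove a L\'evy-It\^o decomposition for tracial families and to identify the filtration algebras of free L\'evy processes.

Tensoring $\frakA$ with the step functions on $\RR$ gives a von Neumann algebra $N_{s,t}$ for every interval $[s,t]$. These algebras are permuted by a flow and satisfy
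$$N_{r,t}=N_{r,s}\ast N_{s,t},\qquad r<s<t.$$
We call any system with these properties a \textit{free noise}, and we call this example the \textit{free Poisson noise} of $\frakA$. The question of this paper is whether the full Fock space accounts for all free noises.

For tensor products the corresponding question has a long history. Araki and Woods \cite{AW66} and Feldman \cite{Fel71} studied when continuous products of Hilbert spaces and of probability spaces are of Fock type. Tsirelson and Vershik \cite{TV98} then found a \textit{black noise}, a continuous product of probability spaces containing no L\'evy process at all. The scaling limit of planar percolation is a later example \cite{SS11}; see also \cite{Tsi04}\cite{Tsi14}\cite{Vid23}. General noncommutative noises were studied in \cite{HKK04}\cite{KS07}, and the full Fock space is treated as a continuous free product in \cite{AN11}. To our knowledge, every free noise in the literature is generated by free L\'evy processes.

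A \textit{L\'evy process} of a free noise $(M_{s,t})$ is a centered, additive, stationary family $x_{s,t}\in M_{s,t}$. The noise is \textit{classical} if its L\'evy processes generate it. It is \textit{black} if it is nontrivial and its only L\'evy process is zero. We say that $\frakA$ has \textit{infinite activity} if its full completion $\frakA''$ contains self-adjoint elements that are fixed by the modular group, have operator norm at most $1$, and have arbitrarily large Hilbert norm. In the tracial case this only excludes the algebras of finite traces. The following theorem collects our results.

\begin{thm*}
Let $\MM=(M_{s,t})$ be a free noise, with respect to a faithful normal state that need not be a trace.
\begin{enumerate}
\item (L\'evy-It\^o decomposition) The L\'evy processes of $\MM$ form a pseudo left Hilbert algebra, and they generate a copy of its free Poisson noise.
\item (Countable additivity) $\MM$ is classical if and only if $[s,t]\mapsto M_{s,t}$ extends to Lebesgue measurable sets, modulo null sets, in such a way that $M_{\bigcup_n A_n}=\bigvee_n M_{A_n}$.
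\end{enumerate}
Now let $\NNN=(N_{s,t})$ be the free Poisson noise of any pseudo left Hilbert algebra of infinite activity.
\begin{enumerate}\setcounter{enumi}{2}
\item (Black noises) There are continuum many pairwise non-isomorphic free black noises with the same von Neumann algebra, state and flow as $\NNN$.
\item (Filtrations) Each of these black noises $(M_{s,t})$ satisfies $M_{-\infty,t}=N_{-\infty,t}$ for all $t$. Moreover, there is a state preserving isomorphism $N_{0,\infty}\to M_{0,\infty}$ that carries $N_{0,t}$ onto $M_{0,t}$ for all $t>0$.
\end{enumerate}
\end{thm*}

The first two statements characterize the image of Yang's functor, and the third shows that it does not contain all continuous free products. By the fourth, blackness cannot be detected from the flow, the filtration or the isomorphism classes of the local algebras. For a single free L\'evy process we obtain a sharp criterion. It singles out exactly the first case in Yang's computation of the filtration algebras.

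\begin{cor*}
Let $(Z_t)_{t\ge0}$ be an additive free L\'evy process with L\'evy triplet $(a,b,\rho)$. The filtration $\big(W^*(Z_s:s\le t)\big)_{t>0}$ is isomorphic to the filtration $(M_{0,t})_{t>0}$ of a free black noise if and only if $b\ne0$ or $\rho(\RR)=\infty$. In particular, $L(\FFF_\infty)$ carries continuum many non-isomorphic free black noises with $M_{s,t}\simeq L(\FFF_\infty)$ for all $s<t$.
\end{cor*}

The construction conjugates each increment of $\NNN$ by a unitary from its recent past. Formally,
$$dX_t\longmapsto u_t\,dX_t\,u_t^*,\qquad u_t\in N_{t-\eps,t}.$$
For a suitable $u$ this is an automorphism that commutes with the flow. It enlarges time intervals by at most $\eps$, yet it shrinks the first chaos by a factor independent of $\eps$. Along a rapidly decreasing sequence of scales, the local algebras of the twisted noises converge while the first chaos disappears.

Passing to a limit over finer and finer scales is the idea of \cite{TV98}. The estimate behind the twisting is the free It\^o isometry of Biane and Speicher \cite{BS98}. The product of two L\'evy processes is their quadratic covariation, as in \cite{Ans00}\cite{Yan25}. Our proof of statement 2 adapts Tsirelson's argument with random sets \cite{Tsi04}\cite{Tsi14}.

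Section 2 recalls free Poisson algebras and introduces free noises. Section 3 proves statements 1 and 2. In Section 4 we construct the twisting automorphisms, and in Section 5 we use them to build black noises and to tell these apart. Section 6 identifies their filtrations and proves the corollary.

\section{Preliminaries}

All Hilbert spaces are separable, and inner products are linear in the second variable. Let $\varphi$ be a faithful normal state on $M$, with GNS vector $\Omega$, modular group $\sigma^\varphi$ and centralizer $M^\varphi$. We write $\|x\|_\varphi=\|x\Omega\|$. On bounded sets this norm induces the strong operator topology. A $\sigma^\varphi$-invariant von Neumann subalgebra $A$ is the range of a $\varphi$-preserving conditional expectation $E_A$ \cite{Tak72}. Consequently, an element $x\in M$ with $x\Omega\in\overline{A\Omega}$ belongs to $A$. We use these facts without further mention.

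\subsection{Free Poisson algebras}

A \textit{pseudo left Hilbert algebra} is an algebra $\frakA$ with an involution $S$ and an inner product, subject to three conditions: each left multiplication $\pi_l(a)$ is bounded, $\langle ab,c\rangle=\langle b,(Sa)c\rangle$, and $S$ is closable. Let $\Delta$ be the modular operator of the closure of $S$. The \textit{free Poisson algebra} $\Gamma(\frakA)$ acts on the full Fock space $\FF(\overline{\frakA})$ and is generated by the operators
$$X(a)=l(a)+l^*(Sa)+\Lambda(\pi_l(a)),\qquad a\in\frakA.$$
Here $l$ denotes a creation operator, and $\Lambda(T)$ applies $T$ to the first tensor factor and vanishes on $\Omega$. Thus $X(a)\Omega=a$ and $\|X(a)\|\le\|a\|+\|Sa\|+\|\pi_l(a)\|$. We write $R_n$ for the free cumulants \cite{NS06}.

\begin{thm}[{\cite[Sections 2--4]{Yan25}}]\label{yang}
\mbox{}
\begin{enumerate}[(1)]
\item The vacuum $\Omega$ is cyclic and separating for $\Gamma(\frakA)$, and its modular operator extends $\FF(\Delta)$.
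\item $R_1(X(a))=0$, and $R_n(X(a_1),\dots,X(a_n))=\langle Sa_1,a_2\cdots a_n\rangle$ for $n\ge2$.
\item Every $a$ in the full algebra $\frakA''$ is a limit of elements $a_n\in\frakA$ in the graph norm of $S$, with $\pi_l(a_n)$ bounded and strongly convergent to $\pi_l(a)$. Hence $\Gamma(\frakA)=\Gamma(\frakA'')$.
\item $\frakA''=\frakA_\psi\oplus\frakA_0$, where $\frakA_\psi$ is the left Hilbert algebra of a n.s.f. weight $\psi$ and $\frakA_0$ has zero multiplication. The algebra $\Gamma(\frakA)$ is the free product of $\Gamma(\frakA_\psi)$ and the free Araki-Woods algebra $\Gamma(\frakA_0)$.
\item If $0<\psi(1)<1$, then $\Gamma(\frakA_\psi)$ has a one dimensional direct summand of weight $1-\psi(1)$.
\end{enumerate}
\end{thm}

We also need Voiculescu's inequality \cite{Voi86} in its nontracial form. If $z_1,\dots,z_n$ are centered and lie in free subalgebras, then
\begin{equation}\label{voi}
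\Big\|\sum_j z_j\Big\|\le\max_j\|z_j\|+\Big(\sum_j\|z_j\|_\varphi^2\Big)^{1/2}+\Big(\sum_j\|z_j^*\|_\varphi^2\Big)^{1/2}.
\end{equation}
Indeed, let $p_j$ be the projection of the free product Hilbert space onto the words that begin in the $j$-th algebra. Then $z_j=p_jz_jp_j+p_jz_jp_j^\perp+p_j^\perp z_jp_j$, and the last two terms have norms $\|z_j\|_\varphi$ and $\|z_j^*\|_\varphi$. Since the $p_j$ are mutually orthogonal, \eqref{voi} follows.

\subsection{Free noises and reduced words}

\begin{defn}
A \textit{free noise} $\MM$ consists of a $W^*$-probability space $(M,\varphi)$, a continuous $\varphi$-preserving flow $(\alpha_h)_{h\in\RR}$, and von Neumann subalgebras $M_{s,t}$, $s<t$, that together generate $M$, such that
\begin{enumerate}[1)]
\item for $r<s<t$, the algebras $M_{r,s}$ and $M_{s,t}$ are free and generate $M_{r,t}$;
\item $\alpha_h(M_{s,t})=M_{s+h,t+h}$.
\end{enumerate}
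An \textit{isomorphism} of free noises preserves the state, the flow and each $M_{s,t}$.

A \textit{L\'evy process} of $\MM$ is a family of centered elements $x_{s,t}\in M_{s,t}$ with $x_{r,s}+x_{s,t}=x_{r,t}$ and $\alpha_h(x_{s,t})=x_{s+h,t+h}$. The \textit{classical part} $M^{\cl}$ is the von Neumann algebra generated by all L\'evy processes. The noise is \textit{classical} if $M^{\cl}=M$, and \textit{black} if $M^{\cl}=\CC\ne M$.
\end{defn}

We put $M_{s,t}=\CC$ when $s\ge t$, and we allow infinite endpoints by taking the generated algebra. For an interval $I$ with endpoints $s,t$ we also write $M_I$ and $x_I$.

If $\PP$ is a finite partition of $\RR$ into intervals, called \textit{cells}, then $(M,\varphi)$ is the free product of the $M_I$, $I\in\PP$. So each $M_I$ is $\sigma^\varphi$-invariant, with a conditional expectation $E_I$. As $\sigma^\varphi$ commutes with $\alpha$, the algebra $M^{\cl}$ is $\sigma^\varphi$-invariant too. Put $\HHH=L^2(M)\ominus\CC\Omega$ and $\HHH_I=L^2(M_I)\ominus\CC\Omega$, and let $P_I$ be the projection onto $\HHH_I$. Then
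\begin{equation}\label{words}
\HHH=\bigoplus_w\HHH_w,\qquad \HHH_w=\HHH_{I_1}\otimes\cdots\otimes\HHH_{I_n},
\end{equation}
where $w=(I_1,\dots,I_n)$ runs over the nonempty words in the cells with $I_j\ne I_{j+1}$. Refining $\PP$ splits each $\HHH_w$ further. Hence the projections onto these subspaces, for all partitions, commute with each other.

Let $\PP_k$, $k\ge0$, be the partition with cut points $2^{-k}\ZZ\cap[-k,k]$. Let $\Pi_{k,c}$ be the projection onto the sum of those $\HHH_w$ for which $w$ involves at most $c$ distinct cells of $\PP_k$. As $k\to\infty$, it decreases to a projection $\Pi_{\infty,c}$. We put $Q=\Pi_{\infty,1}$ and call its range the \textit{first chaos}. The projections $P_{(-\infty,t]}$ and $P_{[t,\infty)}$ are strongly continuous in $t$, by stationarity. Therefore
\begin{equation}\label{chaos}
Q\HHH=\{\xi\in\HHH:\ \xi=P_{(-\infty,t]}\xi+P_{[t,\infty)}\xi\ \text{ for all }t\in\RR\}.
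\end{equation}
In particular, $Q$ commutes with the unitaries implementing $\alpha$. Every L\'evy process satisfies $x_I\Omega\in Q\HHH$, so a nontrivial noise with $Q=0$ is black. The converse will follow from Lemma \ref{dense}.

\begin{eg}\label{poisson}
Let $\frakL$ be the Hilbert algebra of step functions on $\RR$ with bounded support. Given $\frakA$, put $K=\overline{\frakA}$ and let $N=\Gamma(\frakA\odot\frakL)$ act on $\FF=\FF(L^2(\RR,K))$, with the vacuum state $\varphi$. Write $X_{s,t}(a)=X(a\otimes1_{[s,t]})$, and let $N_{s,t}$ be generated by the $X_{s',t'}(a)$ with $s\le s'<t'\le t$. Translation on $L^2(\RR,K)$ induces a flow $\alpha$. By Theorem \ref{yang}(2), this is a classical free noise $\NNN$, the \textit{free Poisson noise} of $\frakA$. By Theorem \ref{yang}(3), it does not change when we replace $\frakA$ by $\frakA''$.

Here $L^2(N_{s,t})=\FF(L^2([s,t],K))$, and the first chaos is the one particle space $L^2(\RR,K)$. The range of $\Pi_{k,c}$ contains all tensors of degree $1,\dots,c$.
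\end{eg}

In this example, let $G_{k,r}$ be the projection onto the Fock space over the complement of $\bigcup_s(s,s+r)$, where $s$ runs over the cut points of $\PP_k$. It decreases in $k$ and in $r$. For fixed $k$, it tends strongly to $1$ as $r\to0$.

\begin{lem}\label{compare}
Let $\MM$ be another free noise on $(N,\varphi)$ with $N_{s+r,t}\subseteq M_{s,t}$ for all $s<t$. Denote its projections by $\Pi^{\MM}_{k,c}$. Then
$$\|(\Pi^{\MM}_{k,c}-\Pi_{k,c})\xi\|\le\|(1-G_{k,r})\xi\|,\qquad\xi\in\FF.$$
\end{lem}
\begin{proof}
The range of $G_{k,r}$ is spanned by $\Omega$ and the reduced words in the algebras $N_{s+r,t}$, where $[s,t]$ runs over $\PP_k$. Such a vector lies in $\HHH_w$ for the same word $w$ in both noises. So the two projections agree on the range of $G_{k,r}$. Their difference has norm at most $1$.
\end{proof}

\section{L\'evy-It\^o decomposition of a free noise}

In this section $\MM$ is an arbitrary free noise.

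\subsection{The pseudo left Hilbert algebra of L\'evy processes}

We first observe that the projection onto the first chaos preserves bounded elements.

\begin{lem}\label{q}
For $z\in M$, the elements $q_k(z)=\sum_{I\in\PP_k}E_I(z-\varphi(z))$ are uniformly bounded and converge $*$-strongly to an element $q(z)\in M$. We have $q(z)\Omega=Qz\Omega$ and $q(z^*)=q(z)^*$. The map $q$ commutes with $\alpha$ and preserves each $M_I$.
\end{lem}
\begin{proof}
Since $q_k(z)\Omega=\Pi_{k,1}z\Omega$ and $q_k(z)^*=q_k(z^*)$, inequality \eqref{voi} gives $\|q_k(z)\|\le3\|z-\varphi(z)\|$. Both $q_k(z)\Omega$ and $q_k(z)^*\Omega$ converge, which proves the first two assertions. The last one holds because $Q$ commutes with the flow and with each $P_I$.
\end{proof}

By \eqref{chaos}, the restrictions of the $P_I$ to $Q\HHH$ define a projection valued measure on $\RR$, and it is covariant for the flow. The Stone-von Neumann-Mackey theorem \cite{Mac49} therefore gives an identification
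$$Q\HHH=L^2(\RR,K)$$
for some Hilbert space $K$, under which $P_I$ is multiplication by $1_I$ and the flow acts by translation. Define
$$\frakA=\{a\in K:\ a\otimes1_{[0,1]}\in M\Omega\}.$$

\begin{lem}\label{dense}
The space $\frakA$ is dense in $K$. The formula $x_I(a)\Omega=a\otimes1_I$ defines a linear bijection $a\mapsto x(a)$ from $\frakA$ onto the L\'evy processes of $\MM$. If $|I|\le1$, then $\|x_I(a)\|\le\|x_{0,1}(a)\|$.
\end{lem}
\begin{proof}
For $a\in\frakA$ and $I\subseteq[0,1]$, we have $x_I(a)=E_I(x_{0,1}(a))$. Translating and adding gives $x_I(a)\in M_I$ for all bounded $I$, together with the norm bound. Conversely, if $x$ is a L\'evy process, then $x_I\Omega=f1_I$ for some $f\in L^2_{\mathrm{loc}}(\RR,K)$. By stationarity $f$ is constant.

For $z\in M_{0,1}$ put $f=q(z)\Omega$. These functions are dense in $L^2([0,1],K)$. The element
$$\int_{-1}^1E_{[0,1]}\big(\alpha_t(q(z))\big)\,dt\in M$$
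sends $\Omega$ to $(\int_0^1f)\otimes1_{[0,1]}$. So $\int_0^1f\in\frakA$, and $\frakA$ is dense.
\end{proof}

We define an involution and a product on $\frakA$ by
$$x_I(Sa)=x_I(a)^*,\qquad x_I(ab)=q\big(x_I(a)x_I(b)\big).$$
The second formula does define a L\'evy process. Indeed, for adjacent intervals $I,J$, the product $x_I(a)x_J(b)$ is a reduced word of length two, so $q$ annihilates it. Lemma \ref{q} also gives $S(ab)=(Sb)(Sa)$.

\begin{thm}\label{levyito}
With these operations $\frakA$ is a pseudo left Hilbert algebra. The assignment $X_I(a)\mapsto x_I(a)$ extends to an isomorphism from its free Poisson noise onto the free noise $(M^{\cl}\cap M_{s,t})_{s<t}$.
\end{thm}
\begin{proof}
a) Let $h=2^{-k}$ with $k\ge1$, and write $x_h(a)=x_{0,h}(a)$. These elements are bounded uniformly in $h$, and $\|x_h(a)\|_\varphi=\sqrt h\,\|a\|$. Write $y_h\approx y_h'$ if $\|y_h-y_h'\|_\varphi=o(\sqrt h)$ as $k\to\infty$. We claim that
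\begin{equation}\label{germ}
x_h(a)x_h(b)\approx x_h(ab),\qquad x_h(a)x_h(b)x_h(c)\approx x_h(ab)x_h(c).
\end{equation}
Consider the centered elements
$$e_I=x_I(a)x_I(b)-|I|\langle Sa,b\rangle-x_I(ab)\in M_I,$$
and put $e_h=e_{[0,h]}$. Let $e^{(k)}$ be the sum of the $e_I$ over the cells of $\PP_k$ in $[0,1]$. Then $e^{(k)}=q_k(z)-q(z)$ for $z=x_{0,1}(a)x_{0,1}(b)$, so $e^{(k)}\to0$ $*$-strongly. By orthogonality and stationarity, $\|e^{(k)}\|_\varphi^2=h^{-1}\|e_h\|_\varphi^2$. Thus $e_h\approx0$, and likewise $e_h^*\approx0$. This gives the first relation.

Next, we have
$$\sum_I\big(e_Ix_I(c)-\varphi(e_Ix_I(c))\big)\Omega=\Pi_{k,1}\,e^{(k)}x_{0,1}(c)\Omega\longrightarrow0.$$
So $e_hx_h(c)\approx\varphi(e_hx_h(c))$. This scalar is $o(h)$ by the Cauchy-Schwarz inequality, and the second relation follows.

b) Left multiplication by a uniformly bounded family preserves $\approx$. Hence
$$x_h(a(bc))\approx x_h(a)x_h(b)x_h(c)\approx x_h(ab)x_h(c)\approx x_h((ab)c),$$
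and the product is associative. From \eqref{germ} we also obtain $\|ab\|\le\|x_{0,1}(a)\|\,\|b\|$ and
$$\langle ab,c\rangle=\lim h^{-1}\langle x_h(a)x_h(b)\Omega,x_h(c)\Omega\rangle=\lim h^{-1}\langle x_h(b)\Omega,x_h(Sa)x_h(c)\Omega\rangle=\langle b,(Sa)c\rangle.$$
Finally, the isometry $a\mapsto a\otimes1_{[0,1]}$ carries $S$ to a restriction of the closable map $z\Omega\mapsto z^*\Omega$. So $\frakA$ is a pseudo left Hilbert algebra.

c) By freeness, stationarity and continuity, $R_n(x_I(a_1),\dots,x_I(a_n))$ is proportional to $|I|$. In the moment-cumulant formula for $I=[0,h]$, every partition with more than one block therefore contributes $O(h^2)$. For $n\ge2$, relation \eqref{germ} gives $x_h(a_2)\cdots x_h(a_n)\approx x_h(a_2\cdots a_n)$. So the constant of proportionality is
$$\lim h^{-1}\varphi\big(x_h(a_1)\cdots x_h(a_n)\big)=\langle Sa_1,a_2\cdots a_n\rangle.$$
Mixed cumulants for non-overlapping intervals vanish. By multilinearity and Theorem \ref{yang}(2), the families $(x_I(a))$ and $(X_I(a))$ have the same $*$-distribution. Both states are faithful, so we obtain an isomorphism $N\to M^{\cl}$, and it intertwines the flows. It maps each $N_I$ into $M_I$. Comparing the decompositions \eqref{words} for the two algebras shows that the image of $N_I$ is all of $M^{\cl}\cap M_I$.
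\end{proof}

Together with Theorem \ref{yang}(4), this writes the classical part of any free noise as the free product of a free Araki-Woods noise and the noise of a free Poisson random weight.

\subsection{Countably additive free noises}

\begin{lem}\label{finite}
For every $c\ge1$, the range of $\Pi_{\infty,c}$ is contained in $L^2(M^{\cl})$. In particular, $\Pi_{\infty,c}=0$ in a black noise.
\end{lem}
\begin{proof}
We use induction on $c$, with the convention $\Pi_{k,0}=0$. Let $\xi=\Pi_{\infty,c}\xi$. Let $\xi_w$ be its component for a word $w=(I_1,\dots,I_n)$ in $\PP_k$ that involves exactly $c$ cells. For $l\ge k$, the vector $\xi_w$ involves at most $c$ cells of $\PP_l$. So in each of its $\PP_l$-components, every $I_j$ is replaced by a single subcell. Letting $l\to\infty$, we get
$$\xi_w\in Q\HHH_{I_1}\otimes\cdots\otimes Q\HHH_{I_n}.$$
By Lemma \ref{dense} this space lies in $L^2(M^{\cl})$. Thus $\xi-\Pi_{k,c-1}\xi\in L^2(M^{\cl})$ for every $k$. Now let $k\to\infty$ and apply the induction hypothesis to $\Pi_{\infty,c-1}\xi$.
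\end{proof}

\begin{thm}\label{additive}
A free noise is classical if and only if there are von Neumann subalgebras $M_A\subseteq M$, indexed by the measurable sets $A\subseteq\RR$ modulo null sets, such that $M_{[s,t]}=M_{s,t}$ and $M_{\bigcup_nA_n}=\bigvee_nM_{A_n}$ for every sequence $(A_n)$.
\end{thm}
\begin{proof}
A classical noise is a free Poisson noise by Theorem \ref{levyito}. Let $M_A$ be generated by the $X(a\otimes f)$ with $f\in L^2\cap L^\infty$ supported in $A$. If $f_n\to f$ in $L^2$ and $\sup_n\|f_n\|_\infty<\infty$, then $X(a\otimes f_n)\to X(a\otimes f)$ strongly. Both required properties follow.

Conversely, suppose that the extension exists, and let $e_A$ be the projection onto $\overline{M_A\Omega}$. Fix an integer $T$, a unit vector $\xi\in\HHH_{[-T,T]}$ and $\delta>0$. There is $p>0$ such that
$$\|\xi-e_{\RR\setminus A}\xi\|^2\le\delta\quad\text{whenever }|A|\le p.$$
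Otherwise this inequality would fail for sets $A_n$ with $|A_n|\le2^{-n}$. But the sets $B_m=\RR\setminus\bigcup_{n\ge m}A_n$ increase to a conull set, so $e_{\RR\setminus A_m}\ge e_{B_m}\to1$, a contradiction.

Choose $0<\gamma<1$ with $2T\gamma/p\le\delta$. For $k\ge T$, form a random set $A$ by including each cell of $\PP_k$ in $[-T,T]$ independently with probability $\gamma$. By Markov's inequality, $|A|>p$ has probability at most $\delta$. If $c(w)$ is the number of distinct cells in $w$, then
$$\sum_w\big(1-(1-\gamma)^{c(w)}\big)\|\xi_w\|^2=\mathbb E\,\|\xi-e_{\RR\setminus A}\xi\|^2\le2\delta.$$
Take $c$ with $(1-\gamma)^c\le1/2$. Then $\|\xi-\Pi_{k,c}\xi\|^2\le4\delta$ for all $k\ge T$. By Lemma \ref{finite}, $\xi$ is within $2\sqrt\delta$ of $L^2(M^{\cl})$. Since $\delta$ and $T$ were arbitrary, $M^{\cl}=M$.
\end{proof}

\section{Twisting a free Poisson noise by adapted unitaries}

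From now on $\NNN$ is the free Poisson noise of a full pseudo left Hilbert algebra $\frakA$, with the notation of Example \ref{poisson}. The symbols $Q$, $\Pi_{k,c}$ and $G_{k,r}$ refer to $\NNN$.

\subsection{Construction}

An \textit{adapted unitary process} is a map $v$ from $\RR$ to the unitary group of $N^\varphi$ with $v_t\in N_{-\infty,t}$ for all $t$. We require $v$ to be right continuous for $\|\cdot\|_\varphi$, with finitely many discontinuities on each bounded interval. It is a \textit{step process} if it is constant on the intervals $I_j=[t_j,t_{j+1})$, $j\in\ZZ$, of a locally finite partition of $\RR$.

\begin{prop}\label{twist}
Each adapted unitary process $v$ determines a normal unital $\varphi$-preserving $*$-endomorphism $\theta_v$ of $N$ that commutes with $\sigma^\varphi$ and has the following properties.
\begin{enumerate}[(1)]
\item For a step process, $\theta_v(x)=v_{t_j}xv_{t_j}^*$ when $x\in N_{I_j}$.
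\item For adapted unitary processes $v,w$ and $b\in\frakA$,
$$\|\theta_v(X_{s,t}(b))-\theta_w(X_{s,t}(b))\|_\varphi\le2\|b\|\Big(\int_s^t\|v_r-w_r\|_\varphi^2\,dr\Big)^{1/2}.$$
\item $Q\,\theta_v(X_{s,t}(b))\Omega$ is the function $r\mapsto1_{[s,t]}(r)\,|\varphi(v_r)|^2\,b$.
\item If $s'\le s$ and $v_r\in N_{s',r}$ for all $r\in[s,t]$, then $\theta_v(N_{s,t})\subseteq N_{s',t}$.
\item If $w$ is a step process, then $\theta_v\circ\theta_w=\theta_{v'}$, where $v'_r=\theta_v(w_r)v_r$.
\item If $v_{r+h}=\alpha_h(v_r)$ for all $r$ and $h$, then $\theta_v$ commutes with $\alpha$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $v$ be a step process and write $v_j=v_{t_j}$. Conjugation by $v_j$ preserves $\varphi$ and $N_{-\infty,t_j}$. So $v_jN_{I_j}v_j^*$ is free from $N_{-\infty,t_j}$, which contains $v_iN_{I_i}v_i^*$ for every $i<j$. The algebras $v_jN_{I_j}v_j^*$ therefore form a free family. Since $N$ is the free product of the $N_{I_j}$, formula (1) defines a state preserving endomorphism. It commutes with $\sigma^\varphi$ and does not change when the partition is refined.

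Put $\FF_j=L^2(N_{-\infty,t_j})$. For $\zeta\in\FF_j$ we have $X_{I_j}(b)\zeta=(b\otimes1_{I_j})\otimes\zeta$. The algebra $N_{-\infty,t_j}$ acts on $\FF_j\otimes L^2(I_j,K)\otimes\FF_j\subseteq\FF$ through the first factor. Hence
\begin{equation}\label{ito}
v_jX_{I_j}(b)v_j^*\Omega=v_j\Omega\otimes(b\otimes1_{I_j})\otimes v_j^*\Omega.
\end{equation}
These subspaces of $\FF$ are orthogonal for different $j$, because the largest time variable lies in $I_j$. As $\varphi$ is a trace on $N^\varphi$, we also have
$$\|v_j\Omega\otimes v_j^*\Omega-w_j\Omega\otimes w_j^*\Omega\|\le2\|v_j-w_j\|_\varphi.$$
Using a common partition that contains $s$ and $t$, we obtain (2) for step processes. Taking the one particle component of \eqref{ito} gives (3).

For general $v$, take partitions with mesh tending to zero, and let $v^{(k)}$ take the value of $v$ at the left endpoint of each interval. Then $v^{(k)}_r\to v_r$ for almost every $r$. By (2), the bounded sequence $\theta_{v^{(k)}}(x)$ converges $*$-strongly for every generator $x=X_{s,t}(b)$, hence for every polynomial in the generators. These maps are contractive and preserve $\|\cdot\|_\varphi$, so the convergence holds for all $x\in N$. The limit $\theta_v$ is a $\varphi$-preserving $*$-endomorphism, hence normal, and it commutes with $\sigma^\varphi$. By (2) it does not depend on the partitions. Properties (2)--(4) pass to the limit. Property (6) follows by translating the partitions.

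For (5), note that $v'$ is adapted by (4) and takes values in $N^\varphi$. Suppose that $w$ equals $w_j$ on $I_j$, and let $x\in N_{I_j}$. Along partitions refining $(I_j)$, we have
$$\theta_{v'}(x)=\lim_k\theta_v(w_j)\,\theta_{v^{(k)}}(x)\,\theta_v(w_j)^*=\theta_v(w_jxw_j^*)=\theta_v(\theta_w(x)).\qedhere$$
\end{proof}

\subsection{Short range automorphisms that shrink the first chaos}

Assume now that $\frakA$ has infinite activity. For each $\eps>0$ we can then fix $a_\eps\in\frakA$ with
$$Sa_\eps=a_\eps=\Delta a_\eps,\qquad\|\pi_l(a_\eps)\|\le1,\qquad\eps\|a_\eps\|^2=1.$$
Put
$$y_t=X_{t-\eps,t}(a_\eps),\qquad u_t=\exp(iy_t/3).$$
The element $y_t$ is self-adjoint and centered, with $\varphi(y_t^2)=1$ and $\|y_t\|\le3$. It lies in $N^\varphi$ by Theorem \ref{yang}(1). Moreover,
\begin{equation}\label{holder}
\|y_t-y_{t'}\|_\varphi^2\le2|t-t'|/\eps.
\end{equation}
So $u$ is an adapted unitary process. For $\ell\in[-\infty,\infty)$, let $\theta_{\eps,\ell}$ be the endomorphism associated with the process that equals $u_t$ for $t\ge\ell$ and $1$ for $t<\ell$. We write $\theta_\eps=\theta_{\eps,-\infty}$.

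\begin{lem}\label{onto}
If $-\infty\le s\le\ell-\eps$ and $s<t\le\infty$, then $\theta_{\eps,\ell}(N_{s,t})=N_{s,t}$.
\end{lem}
\begin{proof}
Write $\theta=\theta_{\eps,\ell}=\theta_v$ and $B_r=\theta(N_{s,r})$. This algebra is $\sigma^\varphi$-invariant, and $B_r\subseteq N_{s,r}$ by Proposition \ref{twist}(4). For real $r\ge\ell$, let $z_r\in N_{s,r}$ be the element with $\theta(z_r)=E_{B_r}(y_r)$. It is self-adjoint and belongs to $N^\varphi$. Put
$$D=\sup_{r\ge\ell}\|y_r-\theta(z_r)\|_\varphi\le1.$$

Take a partition $(t_j)$ of mesh at most $\delta$ that contains $\ell$ if $\ell$ is finite. Define a step process $w$ by $w_r=\exp(-iz_{t_j}/3)$ for $\ell\le t_j\le r<t_{j+1}$, and $w_r=1$ for $r<\ell$. For self-adjoint $y,y'$ in the tracial algebra $N^\varphi$ we have $\|e^{iy}-e^{iy'}\|_\varphi\le\|y-y'\|_\varphi$. Together with \eqref{holder}, this gives
$$\|\theta(w_r)v_r-1\|_\varphi\le\tfrac13\big(D+\sqrt{2\delta/\eps}\,\big)\qquad\text{for all }r.$$
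Let $s\le s'<t'$ with $s',t'$ real, and let $b\in\frakA$. The element $\theta(\theta_w(X_{s',t'}(b)))$ belongs to $B_{t'}$. Compare it with $X_{s',t'}(b)$ using parts (5) and (2) of Proposition \ref{twist}, and let $\delta\to0$. We obtain
\begin{equation}\label{picard}
\|X_{s',t'}(b)-E_{B_{t'}}(X_{s',t'}(b))\|_\varphi\le\tfrac23\,\|b\|\sqrt{t'-s'}\,D.
\end{equation}
For $b=a_\eps$ and $[s',t']=[r-\eps,r]$ with $r\ge\ell$, this says that $D\le\frac23D$. Hence $D=0$. Now \eqref{picard} shows that $B_t$ contains every generator of $N_{s,t}$.
\end{proof}

\begin{prop}\label{shrink}
The map $\theta_\eps$ is an automorphism of $(N,\varphi)$ that commutes with $\alpha$, and
$$\theta_\eps(N_{-\infty,t})=N_{-\infty,t},\qquad\theta_\eps(N_{s,t})\subseteq N_{s-\eps,t}.$$
Let $U_\eps$ be the unitary $x\Omega\mapsto\theta_\eps(x)\Omega$, and put $\kappa=25/27$. Then
$$\limsup_{\eps\to0}\|QU_\eps\xi\|\le\kappa\|Q\xi\|,\qquad\xi\in\FF.$$
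\end{prop}
\begin{proof}
The first assertions follow from Lemma \ref{onto} and parts (4) and (6) of Proposition \ref{twist}.

By part (3) of that proposition, $QU_\eps Q=|\varphi(u_0)|^2Q$. The distribution $\nu$ of $y_0/3$ is supported in $[-1,1]$ and has variance $1/9$. Since $\cos x\le1-x^2/3$ for $|x|\le2$, we get
$$|\varphi(u_0)|^2=\iint\cos(\lambda-\mu)\,d\nu(\lambda)\,d\nu(\mu)\le1-\tfrac2{27}=\kappa.$$

It remains to show that $QU_\eps\zeta\to0$ when $Q\zeta=0$. The free noise $(\theta_\eps^{-1}(N_{s,t}))$ satisfies the hypothesis of Lemma \ref{compare} with $r=\eps$. Hence, for every $k$,
$$\|QU_\eps\zeta\|\le\|U_\eps^*\Pi_{k,1}U_\eps\zeta\|\le\|\Pi_{k,1}\zeta\|+\|(1-G_{k,\eps})\zeta\|.$$
Let first $\eps\to0$ and then $k\to\infty$.
\end{proof}

\section{Construction of free black noises}

We continue to assume that $\frakA$ has infinite activity. Fix a dense sequence $(\xi_j)_{j\ge1}$ in $\HHH=\FF\ominus\CC\Omega$. All scales $\eps$ in this section are taken from the countable set $\{2^{-m}:m\ge0\}$.

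\subsection{Admissible sequences of scales}

For a finite sequence $\be=(\eps_1,\dots,\eps_n)$ with $n\ge1$, put $W_\be=U_{\eps_n}\cdots U_{\eps_1}$. Choose an integer $k(\be)\ge n$ such that
\begin{equation}\label{c1}
\|\Pi_{k(\be),1}W_\be\xi_j\|\le\|QW_\be\xi_j\|+2^{-n},\qquad j\le n.
\end{equation}
Then choose $0<\beta(\be)\le\eps_n/2$ so small that, for all $\eps\le\beta(\be)$ and $j\le n$,
\begin{align}
\|(1-G_{k(\be),2\eps})W_\be\xi_j\|&\le2^{-n},\label{c2}\\
\|QU_\eps W_\be\xi_j\|&\le\kappa\|QW_\be\xi_j\|+2^{-n}.\label{c3}
\end{align}
The last condition can be met by Proposition \ref{shrink}. A finite or infinite sequence is \textit{admissible} if $\eps_{n+1}\le\beta(\eps_1,\dots,\eps_n)$ whenever $n\ge1$ and $\eps_{n+1}$ is defined.

Fix an infinite admissible sequence $\beps$, and put
$$r_n=\sum_{m>n}\eps_m\le2\eps_{n+1},\qquad\Theta_n=\theta_{\eps_n}\circ\cdots\circ\theta_{\eps_1},\qquad N^n_{s,t}=\Theta_n^{-1}(N_{s,t}).$$
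We write $W_n=W_{(\eps_1,\dots,\eps_n)}$ for the unitary implementing $\Theta_n$, and $k_n=k(\eps_1,\dots,\eps_n)$. Proposition \ref{shrink} gives $N^n_{s+r_n,t}\subseteq N^{n+1}_{s+r_{n+1},t}$. So we can define
\begin{equation}\label{limit}
M_{s,t}=\bigvee_{n\ge1}N^n_{s+r_n,t}
\end{equation}
as the weak closure of an increasing union. These algebras are $\sigma^\varphi$-invariant.

\begin{thm}\label{black}
The algebras \eqref{limit} form a free black noise $\MM^\beps$ on $(N,\varphi)$ with flow $\alpha$. Moreover, $M_{-\infty,t}=N_{-\infty,t}$ for every $t$.
\end{thm}
\begin{proof}
a) Each $\Theta_n$ commutes with $\alpha$ and maps $N_{-\infty,t}$ onto itself. This gives $\alpha_h(M_{s,t})=M_{s+h,t+h}$ and $M_{-\infty,t}=N_{-\infty,t}$. In particular, the $M_{s,t}$ generate $N$. For $s<s'<t$, the algebras $N^n_{s+r_n,s'}$ and $N^n_{s'+r_n,t}$ are free for every $n$. So $M_{s,s'}$ and $M_{s',t}$ are free, and both are clearly contained in $M_{s,t}$.

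b) We show that they generate $M_{s,t}$. By stationarity we may take $s'=0$. Since $G_{0,r_n}\ge G_{k_n,2\eps_{n+1}}$, condition \eqref{c2} implies that $W_n^*G_{0,r_n}W_n\to1$ strongly. Let $x\in N^m_{s+r_m,t}$. For $n\ge m$ we have $\Theta_n(x)\in N_{s+r_n,t}$. Once $s+r_n<0$ and $r_n<t$, the vector $G_{0,r_n}W_nx\Omega$ therefore lies in the Fock space over $[s+r_n,0]\cup[r_n,t]$. It follows that
$$W_n^*G_{0,r_n}W_nx\Omega\in\overline{\big(N^n_{s+r_n,0}\vee N^n_{r_n,t}\big)\Omega}\subseteq\overline{(M_{s,0}\vee M_{0,t})\Omega}.$$
Letting $n\to\infty$, we get $x\in M_{s,0}\vee M_{0,t}$. Thus $\MM^\beps$ is a free noise.

c) Denote its projections by $\Pi^\beps_{k,c}$. We have $N_{s+r_n,t}\subseteq\Theta_n(M_{s,t})$, so Lemma \ref{compare} applies to the noise $\Theta_n(\MM^\beps)$ and gives
\begin{equation}\label{approx}
\|(\Pi^\beps_{k,c}-W_n^*\Pi_{k,c}W_n)\xi\|\le\|(1-G_{k,2\eps_{n+1}})W_n\xi\|.
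\end{equation}
Fix $j$ and put $d_n=\|QW_n\xi_j\|$. By \eqref{c3}, $d_{n+1}\le\kappa d_n+2^{-n}$ for $n\ge j$. Hence $d_n\to0$. Combining \eqref{approx}, \eqref{c1} and \eqref{c2}, we find
$$\|\Pi^\beps_{\infty,1}\xi_j\|\le\|\Pi^\beps_{k_n,1}\xi_j\|\le d_n+2\cdot2^{-n}\longrightarrow0.$$
So the first chaos of $\MM^\beps$ is zero. As $N\ne\CC$, the noise is black.
\end{proof}

\subsection{Non-isomorphism}

To distinguish these noises, we compare how fast the number of cells in a word grows as the partition is refined.

\begin{thm}\label{continuum}
There are continuum many admissible sequences $\beps$ whose noises $\MM^\beps$ are pairwise non-isomorphic. This remains true if isomorphisms are not required to intertwine the flows.
\end{thm}
\begin{proof}
Let $\mathcal E$ be the set of infinite admissible sequences, with the product of the discrete topologies. Every finite admissible sequence has infinitely many admissible extensions by one term. So $\mathcal E$ is a nonempty perfect Polish space.

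For $n\ge\max(j,k)$, inequalities \eqref{approx} and \eqref{c2} show that $\Pi^\beps_{k,c}\xi_j$ is within $2^{-n}$ of a vector that depends only on $\eps_1,\dots,\eps_n$. Thus $\beps\mapsto\Pi^\beps_{k,c}\xi_j$ is continuous. Let $\mathcal O_m\subseteq\mathcal E^2$ be the open set of pairs $(\beps,\beps')$ for which there exist $k$ and $c$ with
$$\|\xi_j-\Pi^\beps_{k,c}\xi_j\|<1/m\quad\text{and}\quad\|\Pi^{\beps'}_{k,c}\xi_j\|<1/m,\qquad j\le m.$$

We claim that $\mathcal O_m$ is dense. Let $\be=(\eps_1,\dots,\eps_n)$ be admissible and let $\beps'\in\mathcal E$. By Example \ref{poisson}, there is $c$ such that $\|(1-\Pi_{k,c})W_\be\xi_j\|<1/(2m)$ for all $j\le m$ and all $k$. Since $\MM^{\beps'}$ is black, Lemma \ref{finite} provides $k$ such that $\|\Pi^{\beps'}_{k,c}\xi_j\|<1/m$ for $j\le m$. Now choose $\eps_{n+1}\le\beta(\be)$ so small that
$$\|(1-G_{k,2\eps_{n+1}})W_\be\xi_j\|<1/(2m),\qquad j\le m.$$
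By \eqref{approx}, every $\beps\in\mathcal E$ that begins with $\eps_1,\dots,\eps_{n+1}$ satisfies $(\beps,\beps')\in\mathcal O_m$. This proves the claim.

If $(\beps,\beps')\in\bigcap_m\mathcal O_m$, then there are sequences $(k_m)$ and $(c_m)$ such that, strongly on $\HHH$,
$$\Pi^\beps_{k_m,c_m}\to1\quad\text{and}\quad\Pi^{\beps'}_{k_m,c_m}\to0.$$
A state preserving isomorphism matching the local algebras would give one unitary on $\HHH$ that conjugates $\Pi^\beps_{k,c}$ to $\Pi^{\beps'}_{k,c}$ for all $k$ and $c$. This is impossible, so the non-isomorphic pairs are comeager in $\mathcal E^2$. By Mycielski's theorem \cite[Theorem 19.1]{Kec95}, a comeager subset of $\mathcal E^2$ contains all pairs of distinct points of some Cantor set.
\end{proof}

\section{Filtration algebras of free black noises}

Theorem \ref{black} identifies the filtration that starts at time $-\infty$. To identify the one that starts at time $0$, we switch off the $n$-th twist before time $r_{n-1}$.

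\begin{thm}\label{filtration}
For every infinite admissible sequence, there is a state preserving isomorphism $\Phi:N_{0,\infty}\to M_{0,\infty}$ with $\Phi(N_{0,t})=M_{0,t}$ for all $t>0$.
\end{thm}
\begin{proof}
Put $\theta_n'=\theta_{\eps_n,r_{n-1}}$ and $\Theta_n'=\theta_n'\circ\cdots\circ\theta_1'$. Since $r_{n-1}-\eps_n=r_n$, Lemma \ref{onto} shows that $\theta_n'$ restricts to an automorphism of $N_{s,t}$ whenever $s\le r_n$. The sequence $(r_n)$ decreases, so $\Theta_n'$ restricts to an automorphism of $N_{r_n,t}$ for every $t\le\infty$. Define
$$\Phi_n=\Theta_n^{-1}\circ\Theta_n'|_{N_{r_n,\infty}},\qquad\text{so that}\quad\Phi_n(N_{r_n,t})=N^n_{r_n,t}.$$
By Proposition \ref{twist}(2), the maps $\theta_{n+1}'$ and $\theta_{\eps_{n+1}}$ agree on $N_{r_n,\infty}$. For $x\in N_{r_n,\infty}$ we have $\Theta_n'(x)\in N_{r_n,\infty}$, and therefore
$$\Phi_{n+1}(x)=\Theta_n^{-1}\theta_{\eps_{n+1}}^{-1}\theta_{n+1}'\Theta_n'(x)=\Phi_n(x).$$
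The maps $\Phi_n$ are thus compatible, and they preserve the faithful state $\varphi$. They extend to an isomorphism $\Phi$ defined on $\bigvee_nN_{r_n,\infty}=N_{0,\infty}$. It carries $N_{0,t}=\bigvee_nN_{r_n,t}$ onto $\bigvee_nN^n_{r_n,t}=M_{0,t}$.
\end{proof}

The next lemma shows that some assumption on the activity is necessary.

\begin{lem}\label{atom}
Let $\MM$ be a free noise. Suppose that some $M_{0,t}$ contains a central projection $z\ne0,1$ with $M_{0,t}z=\CC z$. Then $\MM$ is not black.
\end{lem}
\begin{proof}
Let $\chi$ be the normal character of $M_{0,t}$ given by $xz=\chi(x)z$. Consider the intervals $I$ into which $\PP_k$ cuts $[0,t]$. Let $z_I$ be the support of $\chi|_{M_I}$. It is central in $M_I$, so it lies in $M^\varphi$, and $xz_I=\chi(x)z_I$ for $x\in M_I$.

The projection $p=\bigwedge_Iz_I$ satisfies $xp=\chi(x)p$ for all $x\in M_{0,t}$. Taking $x=z$ gives $p\le z$. Since $\varphi$ is a trace on $M^\varphi$, we obtain
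$$1-\varphi(z)\le1-\varphi(p)\le\sum_I(1-\varphi(z_I)).$$
On the other hand, $E_I(z)=\varphi(z)\varphi(z_I)^{-1}z_I$. Hence
$$\|\Pi_{k,1}z\Omega\|^2=\varphi(z)^2\sum_I\big(\varphi(z_I)^{-1}-1\big)\ge\varphi(z)^2(1-\varphi(z))>0.$$
The bound does not depend on $k$, so $Q\ne0$. By Lemma \ref{dense}, $\MM$ has a nonzero L\'evy process.
\end{proof}

\begin{cor}\label{sharp}
Let $\NNN$ be a classical free noise with a tracial state, and write its full algebra of L\'evy processes as $\frakA_\tau\oplus\frakA_0$. The filtration $(N_{0,t})_{t>0}$ is isomorphic to that of a free black noise if and only if $\frakA_0\ne0$ or $\tau(1)=\infty$.
\end{cor}
\begin{proof}
Since the state is tracial, $\Delta=1$. If $\frakA_0\ne0$, it contains self-adjoint elements of arbitrarily large norm with $\pi_l=0$. If $\tau(1)=\infty$, there are projections of arbitrarily large finite trace. In both cases the algebra has infinite activity, and Theorems \ref{black} and \ref{filtration} apply.

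Otherwise $N_{0,t}$ is the free Poisson algebra of a trace of total mass $t\tau(1)<\infty$. If $\tau(1)=0$, the filtration is trivial, which is impossible for a black noise. If $\tau(1)>0$ and $t\tau(1)<1$, then $N_{0,t}$ has a one dimensional summand by Theorem \ref{yang}(5). Lemma \ref{atom} then excludes a black noise with this filtration.
\end{proof}

We can now prove the corollary in the introduction. By \cite[Section 8]{Yan25}, the filtration of a free L\'evy process with triplet $(a,b,\rho)$ is that of the free Poisson noise of $(L^2\cap L^\infty)(\RR,\rho)\oplus\frakA_0$. Here $\frakA_0$ is one dimensional if $b\ne0$, and zero if $b=0$. So the criterion follows from Corollary \ref{sharp}. For free Brownian motion, the algebras $N$ and $N_{s,t}$ are all isomorphic to $L(\FFF_\infty)$ \cite{VDN92}. The last assertion then follows from Theorems \ref{continuum} and \ref{filtration}.

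\begin{eg}
Let $\psi$ be any n.s.f. weight, and let $\CC\xi$ be the one dimensional algebra with zero multiplication. Then $\frakA_\psi\oplus\CC\xi$ has infinite activity, so our theorems apply to it. They also apply to every algebra with zero multiplication for which $1$ is an eigenvalue of $\Delta$. If $\Delta$ has eigenvalues $1,\lambda,\lambda^{-1}$ with $0<\lambda<1$, the local algebras are free Araki-Woods factors of type $\mathrm{III}_\lambda$ \cite{Shl97}. Adding a second pair of eigenvalues $\mu,\mu^{-1}$ with $\log\mu/\log\lambda$ irrational gives type $\mathrm{III}_1$. Thus there are free black noises of type $\mathrm{III}_\lambda$ for every $0<\lambda\le1$.
\end{eg}

\begin{rmk}
Theorem \ref{levyito} removes the trace from the L\'evy-It\^o decomposition of \cite[Section 7]{Yan25} for families that belong to a noise with a faithful state. It does not address infinitely divisible families that have no such realization. Two further questions are left open here. Our twisting uses unitaries in the centralizer, so it says nothing about free Poisson noises with trivial centralizer. We also do not know whether every free noise has the filtration of a classical one.
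\end{rmk}

\end{document}
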